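\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cb}{{\mathcal B}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cy}{{\mathcal Y}}
\newcommand{\cz}{{\mathcal Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
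\newcommand{\F}{\mathbb F}
\newcommand{\1}{{\bf 1}}
\newcommand{\id}{{\rm id}}
\newcommand{\rev}{{\rm rev}}
\newcommand{\Vect}{{\rm Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FPdim}{FPdim}
\def\pf{\noindent{\bf Proof: \,}}

\begin{document}

\title[Mirrors of rational vertex operator algebras]{Mirrors of rational vertex operator algebras and weakly group-theoretical categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strongly rational vertex operator algebra with positive conformal weights and weakly group-theoretical module category has a mirror, and so is a commutant in a holomorphic vertex operator algebra. More generally, we show that the realizability of a modular category depends only on its core. We then characterize the module categories of extensions of lattice orbifolds. All modular categories of odd dimension $p^aq^b$ occur, but some unitary weakly group-theoretical ones do not.
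\end{abstract}
\maketitle

\section{Introduction}

Mirror extensions were introduced by Xu for conformal nets \cite{X} and carried over to vertex operator algebras in \cite{DJX}. Lin \cite{L} established them in general by showing that two rational mutual commutants have braid-reversed equivalent categories of modules. His construction starts from such a pair, so one wants to know which vertex operator algebras belong to one. Call a strongly rational vertex operator algebra $V$ {\em positive} if every irreducible module other than $V$ has positive conformal weight. A {\em mirror} of $V$ is a positive $W$ whose module category $\cc_W$ is braided equivalent to $\cc_V^{\rev}$. For positive $W$ this holds exactly when $V$ and $W$ are mutual commutants in a holomorphic vertex operator algebra. It is conjectured that $\cc_V^{\rev}$ is a module category for every positive $V$ \cite[Conjecture 2.1]{DLRW}. Mirrors are known for lattice vertex operator algebras, for the unitary minimal models and for affine vertex operator algebras of types $A$ to $E$. They also pass to suitable cosets and extensions, and to orbifolds when an equivariant mirror is given \cite{B1}, \cite{DNR}, \cite{DLRW}.

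This conjecture is part of the reconstruction problem, which asks whether every unitary modular category is {\em realized}, that is, braided equivalent to $\cc_V$ for a positive $V$. Evans and Gannon treated the twisted doubles of finite groups \cite{EG}. Tambara--Yamagami categories were considered in \cite{B2}, and further families were obtained from orbifolds of lattice vertex operator algebras by Gannon and Riesen \cite{GR}. Riesen recently removed the last rationality hypothesis on finite orbifolds \cite{R}. All these examples are {\em weakly group-theoretical} in the sense of \cite{ENO2}, a class that contains every fusion category of Frobenius-Perron dimension $p^aq^b$. It is natural to expect that lattice orbifolds and their extensions realize the whole class.

In this paper we prove the mirror conjecture for all weakly group-theoretical categories, and we show that this expectation is false. Both results rest on a reduction that holds for arbitrary modular categories. The {\em core} of a modular category \cite{DGNO} is a pair $(\cb,\Gamma)$, where $\cb$ is obtained by condensing a maximal Tannakian subcategory and $\Gamma$ is a finite group of classes of braided autoequivalences of $\cb$. We show that a category is realized if and only if $\cb\simeq\cc_U$ for a positive $U$ such that $\Gamma$ is induced by a finite group of automorphisms of $U$ (Theorem \ref{core}). Thus the gauge group and the cohomological data of the gauging play no role. The proof combines the categorical form of Lin's theorem with the idea, taken from \cite{EG}, of enlarging a finite group to remove a cohomology class. Changing only the class in $H^3$ was treated earlier in \cite{DNR}. The same argument gives a mirror for every positive $V$ such that $\cc_V$ is weakly group-theoretical (Theorem \ref{mirror}). Nothing is assumed about how $V$ was constructed.

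We then prove that a modular category belongs to an extension of a lattice orbifold if and only if its core is the discriminant form of a positive definite even lattice, with $\Gamma$ induced by isometries of the lattice (Theorem \ref{lattice}). In odd dimension this becomes an explicit parity condition (Theorem \ref{odd}). It holds for all modular categories of odd dimension $p^aq^b$, which are therefore realized. It fails for a $\Z/55$-gauging of a pointed category with $109^2$ simple objects. In a second example the obstruction is an ideal class of $\Q(\cos\frac{2\pi}{163})$ (Theorem \ref{examples}). The arithmetic is modelled on the local-global obstructions for isometries of unimodular lattices in \cite{GM}, \cite{Ba}.

We do not prove the mirror conjecture for arbitrary positive $V$, and we do not know whether our two examples are realized by vertex operator algebras of some other kind.

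Section 2 collects the results we use on tensor categories and vertex operator algebras. Section 3 proves the reduction to the core and constructs mirrors. Section 4 treats lattice orbifolds.

\section{Preliminaries}

\subsection{Preliminaries on tensor categories}
A {\em modular category} will mean a nondegenerate braided fusion category over $\C$. Equivalences between them are braided, and $\Aut^{br}(\cb)$ is the group of isomorphism classes of braided autoequivalences of $\cb$. The centralizer of a fusion subcategory $\ce\subset\cd$ is written $\ce'$. If $\cd$ is modular, then $\FPdim\ce\cdot\FPdim\ce'=\FPdim\cd$.

\subsubsection{Etale algebras}
We follow \cite{DMNO} and \cite{DNO}. Let $A$ be a connected etale algebra in a modular category $\cd$. The category $\cd_A^0$ of local $A$-modules is modular, of dimension $\FPdim\cd/(\FPdim A)^2$. We call it a {\em condensation} of $\cd$. Connected etale algebras in $\cd_A^0$ are the same as connected etale algebras in $\cd$ containing $A$, and they have the same local modules. For a fusion subcategory $\ce$, the largest subobject $A\cap\ce$ of $A$ lying in $\ce$ is a connected etale subalgebra. The group of algebra automorphisms of $A$ is finite, since twisting $A$ by distinct automorphisms gives nonisomorphic simple $A$-bimodules.

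The algebra $A$ is {\em Lagrangian} if $\cd_A^0=\Vect$. The category $\cd^{\rev}\bt\cd$ contains a {\em canonical} Lagrangian algebra $\bigoplus_XX^*\bt X$. It meets each factor in $\1$, and its isomorphism class is fixed by $\alpha\bt\alpha$ for all $\alpha\in\Aut^{br}(\cd)$. The first part of the next theorem is the categorical form of the main result of \cite{L}.

\begin{theorem}\label{glue}
{\rm (i)} \cite[Theorem 3.6]{DNO} Let $\cc,\cd$ be modular and let $A$ be a Lagrangian algebra in $\cc^{\rev}\bt\cd$ with $A\cap\cc^{\rev}=\1$. Then $\cc\simeq\cd^0_{A\cap\cd}$.\\
{\rm (ii)} \cite[Theorem 4.10]{DMNO} If $\cf_0$ is a fusion subcategory of a fusion category $\cf$, then the Drinfeld center $\cz(\cf_0)$ is a condensation of $\cz(\cf)$.
\end{theorem}

A {\em metric group} is a finite abelian group $P$ with a nondegenerate quadratic form $q:P\to\C^\times$. Pointed modular categories are the categories $\cc(P)$ of metric groups, and $\Aut^{br}(\cc(P))$ is the isometry group $O(P)$. Isomorphism classes of connected etale algebras in $\cc(P)$ correspond to isotropic subgroups $I\subset P$, and the condensation by $I$ is $\cc(I^\perp/I)$.

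\subsubsection{Gaugings and cores}
We follow \cite{DGNO}. Let $\ce=\Rep(G)$ be a Tannakian subcategory of a modular category $\cd$, and let $R=\Fun(G)\in\ce$ be the regular algebra. The category of $R$-modules is a faithfully graded braided $G$-crossed category $\cf=\bigoplus_{g\in G}\cf_g$, and $\cd$ is its equivariantization $\cf^G$. The component $\cb=\cf_1=\cd^0_R$ is modular, $G$ acts on it, and $\ce'=\cb^G$. We say that $\cd$ is a {\em $G$-gauging} of $\cb$. Then $\FPdim\cd=|G|^2\FPdim\cb$. A $G$-gauging of $\Vect$ is a {\em twisted double} $\cz(\Vect_G^\omega)$. Products and reverses of twisted doubles are twisted doubles.

\begin{lemma}\label{equivariant}
Let $\cd$ be a $G$-gauging of $\cb$, let $H\subset G$ be a subgroup, and let $\Lambda$ be a connected etale algebra in $\cb$ with an $H$-equivariant structure. Then $A=\Ind_H^G\Lambda\in\cb^G$ is a connected etale algebra, and $\cd_A^0$ is an $H$-gauging of $\cb^0_\Lambda$ for the induced action.
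\end{lemma}
\pf The algebra $A$ contains $\Fun(G/H)$. The local modules over this subalgebra form $(\bigoplus_{h\in H}\cf_h)^H$, an $H$-gauging of $\cb$ in which $A$ becomes $\Lambda$. So we may assume $H=G$. Since $\Lambda$ is connected in $\cb$, we have $A\cap\ce=\1$, and $X\mapsto X\ot A$ embeds $\ce$ in $\cd_A^0$. The local modules in $\cd_A^0$ over the image of $R$ are the local $R\ot A$-modules in $\cd$. They form $\cb^0_\Lambda$, and $G$ acts on them through its action on $R$. \qed

\medskip
If $\ce$ is a maximal Tannakian subcategory, let $\Gamma$ be the image of $G$ in $\Aut^{br}(\cb)$. The pair $(\cb,\Gamma)$ is the {\em core} of $\cd$. Recall that a fusion category is weakly group-theoretical if it is Morita equivalent to an iterated extension of $\Vect$ by finite groups \cite{ENO2}.

\begin{theorem}\label{natale}
{\rm (i)} \cite[Section 5]{DGNO} Up to equivalence, the core does not depend on the choice of $\ce$.\\
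{\rm (ii)} \cite{N2} If $\cd$ is weakly group-theoretical, then $\cb$ is pointed or is the product of a pointed category and an Ising category.
\end{theorem}

\subsection{Preliminaries on vertex operator algebras}
A vertex operator algebra $V$ is {\em strongly rational} if it is simple, self dual, of CFT type, rational and $C_2$-cofinite. Its module category $\cc_V$ is then modular \cite{H}, and $\cc_{V\ot W}\simeq\cc_V\bt\cc_W$. If $V$ is positive, all simple objects of $\cc_V$ have positive dimension \cite{DJX1}. An {\em extension} of $V$ will mean a strongly rational vertex operator algebra containing $V$ with the same conformal vector.

\subsubsection{Extensions and orbifolds}
\begin{theorem}[\cite{HKL}, \cite{CKM}, \cite{L}]\label{ext}
An extension of a strongly rational $V$ is a connected etale algebra $A$ in $\cc_V$, and its module category is $(\cc_V)^0_A$. If $V$ is positive, every connected etale algebra in $\cc_V$ arises in this way from a positive extension.
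\end{theorem}
For the second statement, note that $A$ has nonzero dimension and therefore trivial twist \cite{FFRS}. An irreducible local $A$-module other than $A$ does not contain $V$, so its conformal weight is positive. In particular, realized categories are closed under products and condensations.

\begin{theorem}[\cite{R}, \cite{M2}, \cite{M1}]\label{orb}
Let $V$ be strongly rational and let $K\subset\Aut(V)$ be finite. Then $V^K$ is strongly rational, and each of its irreducible modules occurs in an irreducible $x$-twisted $V$-module for some $x\in K$. The category $\cc_{V^K}$ is a $K$-gauging of $\cc_V$, where $K$ acts by twisting modules with automorphisms.
\end{theorem}

\subsubsection{Lattice orbifolds}
Lattices are even and positive definite unless we say otherwise. For a lattice $L$, let $D(L)=L^*/L$ with the form $q(x)=e^{\pi i(x,x)}$. Every metric group is of this form \cite{Ni}. An isotropic subgroup $I\subset D(L)$ determines an overlattice $L_I$ with $D(L_I)=I^\perp/I$. The vertex operator algebra $V_L$ is positive, with module category $\cc(D(L))$. By \cite{DN}, the groups $\Aut(V_L)$ and $O(L)$ have the same image in $O(D(L))$, and this is also the image of the finite subgroup $O(\hat L)\subset\Aut(V_L)$.

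We say that $V$ is {\em of lattice type} if it is an extension of $V_L^K$ for some lattice $L$ and some finite $K\subset\Aut(V_L)$. This class is closed under tensor products and extensions.

\begin{lemma}\label{positive}
Let a finite group $K$ act, not necessarily faithfully, on a positive $U$. Let $K$ act on $E=V_{E_8}^{\ot m|K|}$ by permuting the factors as $m$ regular orbits. For large $m$, the orbifold $(U\ot E)^K$ is positive.
\end{lemma}
\pf An irreducible $x$-twisted module of $U\ot E$ is a tensor product of irreducible $x$-twisted modules of $U$ and $E$. There are finitely many for $U$, so their weights are bounded below independently of $m$. A cycle of length $k$ contributes $(k^2-1)/3k$ to the conformal weight for $E$ \cite{BDM}, so this weight is at least $m/2$ if $x\neq1$. Hence, for large $m$, all twisted modules with $x\ne1$ have positive weights. In the irreducible untwisted modules, only the multiples of the vacuum have weight at most $0$. Now apply Theorem \ref{orb}. \qed

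\section{Mirrors of vertex operator algebras}

We first record a version of the theorem of Evans and Gannon \cite{EG} (see also \cite{GR}) that keeps track of positivity and lattice type.

\begin{lemma}\label{double}
Every twisted double is realized by a positive vertex operator algebra of lattice type.
\end{lemma}
\pf Let $\omega\in H^3(G,\C^\times)$. It comes from a class with finite coefficients. A free profinite group has cohomological dimension at most one, so there is a surjection of finite groups $\tilde G\to G$ along which $\omega$ pulls back to $1$. By Lemma \ref{positive} and Theorem \ref{orb}, a positive lattice orbifold realizes $\cz(\Vect^\alpha_{\tilde G})$ for some $\alpha$. If $\alpha^n=1$, then $\Vect_{\tilde G}$ is the diagonal subcategory of $(\Vect^\alpha_{\tilde G})^{\bt n}$. By Theorem \ref{glue}(ii), $\cz(\Vect_{\tilde G})$ is a condensation of $\cz(\Vect^\alpha_{\tilde G})^{\bt n}$.

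There is a surjective tensor functor $\Vect_{\tilde G}\to\Vect_G^\omega$. Taking duals with respect to the module category $\Vect_G^\omega$ turns it into an embedding of fusion categories \cite[Proposition 5.3]{ENO1}. Since the center is a Morita invariant, Theorem \ref{glue}(ii) shows that $\cz(\Vect_G^\omega)$ is a condensation of $\cz(\Vect_{\tilde G})$. Theorem \ref{ext} completes the proof. \qed

\medskip
The next result lets us pass from one gauging to another. Its hypothesis concerns only the isomorphism class of an algebra, and no coherence is required.

\begin{proposition}\label{transfer}
Let $\cd_i$ be a $G_i$-gauging of $\cb_i$ for $i=1,2$. Let $\Lambda$ be a Lagrangian algebra in $\cb_1^{\rev}\bt\cb_2$ with $\Lambda\cap\cb_1^{\rev}=\1$. Suppose that for every $g\in G_1$ there is $k\in G_2$ such that $(g,k)\Lambda\cong\Lambda$ as algebras. Then $\cd_1$ is a condensation of $\cd_2\bt\cz$ for some twisted double $\cz$.
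\end{proposition}
\pf Let $G$ be the set of triples $(g,k,\phi)$, where $(g,k)\in G_1\times G_2$ and $\phi:(g,k)\Lambda\to\Lambda$ is an algebra isomorphism. Composition makes $G$ a group. It is finite because $\Aut(\Lambda)$ is finite, and it maps onto $G_1$ by hypothesis. The group $G$ acts on $\cb_1^{\rev}\bt\cb_2$ through $G_1\times G_2$, and the maps $\phi$ give $\Lambda$ a $G$-equivariant structure.

The category
$$\cx=\cd_1^{\rev}\bt\cd_2\bt\cz(\Vect_G)$$
is a gauging of $\cb_1^{\rev}\bt\cb_2$ by $G_1\times G_2\times G$, the last factor acting trivially. Embed $G$ diagonally in this product, and let $A_1\in\cx$ be the algebra induced from $\Lambda$. By Lemma \ref{equivariant}, $\cy=\cx^0_{A_1}$ is a $G$-gauging of $\Vect$, and so is a twisted double.

We claim that $A_1\cap\cd_1^{\rev}=\1$. A simple object $X$ of $\cd_1^{\rev}$ occurring in $A_1$ lies in $(\cb_1^{\rev})^{G_1}$. For such $X$, Frobenius reciprocity gives
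$$\Hom_{\cx}(X,A_1)=\Hom_{\cb_1^{\rev}\bt\cb_2}(X\bt\1,\Lambda)^G=\Hom_{\cb_1}(X,\1)^{G_1}=\Hom_{\cd_1}(X,\1).$$
The second equality holds because $\Lambda\cap\cb_1^{\rev}=\1$ and $G\to G_1$ is onto. This proves the claim.

Now regard the canonical algebra of $\cy\bt\cy^{\rev}$ as an algebra $A$ in $\cx\bt\cy^{\rev}$ containing $A_1$. It is Lagrangian and $A\cap\cx=A_1$, so $A\cap\cd_1^{\rev}=\1$. By Theorem \ref{glue}(i), $\cd_1$ is a condensation of $\cd_2\bt\cz(\Vect_G)\bt\cy^{\rev}$. \qed

\begin{theorem}\label{core}
{\rm (i)} Let $U$ be positive and let $K\subset\Aut(U)$ be finite. Let $\cd$ be a $G$-gauging of $\cc_U$ such that the image of $G$ in $\Aut^{br}(\cc_U)$ lies in the image of $K$. Then $\cd$ is realized. If $U$ is a lattice vertex operator algebra, then $\cd$ is realized by a positive vertex operator algebra of lattice type.\\
{\rm (ii)} A modular category with core $(\cb,\Gamma)$ is realized if and only if there are a positive $U$, an equivalence $\cc_U\simeq\cb$ and a finite $K\subset\Aut(U)$ whose image in $\Aut^{br}(\cb)$ contains $\Gamma$.
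\end{theorem}
\pf (i) Choose $E$ as in Lemma \ref{positive}. Since $E$ is holomorphic, the module category $\cd_2$ of $(U\ot E)^K$ is a $K$-gauging of $\cc_U$ for the given action. The canonical algebra of $\cc_U^{\rev}\bt\cc_U$ satisfies the hypothesis of Proposition \ref{transfer}. Hence $\cd$ is a condensation of $\cd_2\bt\cz$ for a twisted double $\cz$. Now apply Lemma \ref{double} and Theorem \ref{ext}.

(ii) The condition is sufficient by (i). Conversely, let $V$ be positive and let $\Rep(G)\subset\cc_V$ be a maximal Tannakian subcategory. The algebra $\Fun(G)$ is a positive extension $U$ of $V$ with $\cc_U\simeq\cb$. The group $G$ acts on $U$ with fixed points $V$ and induces $\Gamma$. \qed

\medskip
The following corollary weakens the equivariance hypothesis in the orbifold theorem of \cite[Section 4]{DLRW}.

\begin{corollary}
Let $V$ be positive with a mirror $W$, and let $G\subset\Aut(V)$ be finite. Suppose that the image of $G$ in $\Aut^{br}(\cc_V)\cong\Aut^{br}(\cc_W)$ lies in the image of a finite subgroup of $\Aut(W)$, as happens when it is trivial. Then $\cc_{V^G}^{\rev}$ is realized.
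\end{corollary}
\pf The category $\cc_{V^G}^{\rev}$ is a $G$-gauging of $\cc_W$, so Theorem \ref{core}(i) applies. \qed

\medskip
We can now construct mirrors. We use $V$ itself as the main ingredient. This is necessary, since Section 4 shows that lattice orbifolds do not realize all the categories concerned.

\begin{theorem}\label{mirror}
Let $V$ be a positive vertex operator algebra such that $\cc_V$ is weakly group-theoretical. Then $V$ has a mirror $W$, which can be taken to be an extension of $V^{\ot15}\ot T$ with $T$ of lattice type. Moreover, $V$ and $W$ are mutual commutants in a holomorphic extension of $V\ot W$.
\end{theorem}
\pf Write $\cc_V$ as a $G$-gauging of $\cb$, using a maximal Tannakian subcategory. We construct a Lagrangian algebra $\Lambda$ in $\cb^{\bt16}$ that meets the first factor in $\1$, and whose isomorphism class is fixed by $\alpha^{\bt16}$ for all $\alpha\in\Aut^{br}(\cb)$.

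We use Theorem \ref{natale}(ii). If $\cb$ is pointed, let $A_0=\1\in\cb\bt\cb$. Otherwise let $\psi$ be the fermion of the Ising factor, and let $A_0=\1\oplus(\psi\bt\psi)$ with its unique etale algebra structure. The object $\psi$ is the only nontrivial simple object in the adjoint subcategory of $\cb$, so it is fixed by every $\alpha$. If $\sigma$ is the Ising object of dimension $\sqrt2$, then the free $A_0$-module on $\sigma\bt\sigma$ is a sum of two invertible objects. Thus in both cases $(\cb\bt\cb)^0_{A_0}=\cc(P)$ for a metric group $(P,q)$. For each $\alpha$, a choice of isomorphism $(\alpha\bt\alpha)A_0\cong A_0$ induces an isometry $\bar\alpha$ of $P$.

Let $e$ be the exponent of $P$ and write $2e-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integral $4\times4$ matrix $M$ with $M^tM=(2e-1)I_4$. Then $M$ is invertible on $P^4$, and $q(Mx)=q(x)^{-1}$ for $x\in P^4$. Hence
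$$I=\{(x,Mx)\mid x\in P^4\}\subset P^8$$
is isotropic and $I=I^\perp$. It meets the first copy of $P$ trivially, and it is stable under the diagonal action of $O(P)$. Let $\Lambda$ be the corresponding Lagrangian algebra in $\cb^{\bt16}$, which contains $A_0^{\bt8}$. It meets the first $\cb\bt\cb$ in $A_0$, and so meets the first $\cb$ in $\1$. Since $\bar\alpha$ preserves $I$, and $I$ determines its algebra up to isomorphism, we have $\alpha^{\bt16}\Lambda\cong\Lambda$.

Apply Proposition \ref{transfer} to $\cd_1=\cc_V^{\rev}$ and $\cd_2=\cc_V^{\bt15}$, taking $k=(g,\dots,g)$. It shows that $\cc_V^{\rev}$ is a condensation of $\cc_V^{\bt15}\bt\cz$ for a twisted double $\cz$. Lemma \ref{double} and Theorem \ref{ext} give $W$. Finally, the canonical algebra of $\cc_V\bt\cc_W$ is a holomorphic extension of $V\ot W$. It meets each factor in $\1$, so $V$ and $W$ are mutual commutants in it. \qed

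\section{Module categories of lattice orbifolds}

\subsection{The lattice criterion}
Call a modular category a {\em lattice gauging} if it is a $G$-gauging of $\cc(D(L))$ for some lattice $L$, with the image of $G$ in $O(D(L))$ contained in the image of $O(L)$.

\begin{proposition}\label{condense}
Every condensation of a lattice gauging is a lattice gauging.
\end{proposition}
\pf Let $\cd$ be such a $G$-gauging of $\cb=\cc(D(L))$, with $\ce$, $R$ and $\cf$ as in Section 2.1.2. Let $A$ be a connected etale algebra in $\cd$. We argue by induction on $\FPdim\cd$.

If $A\cap\ce\neq\1$, then $A\cap\ce=\Fun(G/H)$ for a proper subgroup $H$. Condensing it gives an $H$-gauging of $\cb$, and induction applies. Suppose next that $A\cap\ce=\1$ but $A\cap\ce'\neq\1$. Then $A\cap\ce'$ is a $G$-equivariant etale algebra in $\cb$, and it is connected in $\cb$ because $\Hom(R,A)=\C$. It corresponds to a nonzero $G$-stable isotropic subgroup $I$. By Lemma \ref{equivariant}, condensing it gives a $G$-gauging of $\cc(D(L_I))$. Isometries of $L$ that preserve $I$ also preserve $L_I$, so this is a lattice gauging, and induction applies again.

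We may therefore assume $A\cap\ce'=\1$. The image of $A$ in $\cf$ is a separable algebra $S=\bigoplus_gS_g$ with $S_1=\1$. Being separable and connected, $S$ is simple as a left module over itself. Let $N=\{g\mid S_g\neq0\}$. For $g\in N$ the multiplication $S\ot S_g\to S$ is then onto. It follows that $N$ is a subgroup, which is normal by equivariance, and that the maps $S_h\ot S_g\to S_{hg}$ are onto for $g,h\in N$.

Put $Q=S_{g^{-1}}\ot S_g$, with multiplication $\mu:Q\to\1$. By associativity, $\mu\ot\id=\id\ot\mu$ as maps $Q\ot Q\to Q$. On $\ker\mu\ot Q$ the first map is zero, while the second has image $\ker\mu$. So $\ker\mu=0$. Hence each $S_g$ is invertible and $S_h\ot S_g\cong S_{hg}$. In particular $\FPdim A=|N|$, and
\begin{equation}\label{dim}
\FPdim\cd_A^0=|G/N|^2\FPdim\cb.
\end{equation}

The fusion subcategory generated by $\ce$ and $A$ is the equivariantization of the pointed subcategory $\{S_g\mid g\in N\}$ of $\cf$, so it has dimension $|G||N|$. Its centralizer $\cg\subset\ce'$ has dimension $|G/N|\FPdim\cb$. The double braiding of a representation of $G$ with an object of degree $g$ is the action of $g$, so $\cg\cap\ce=\Rep(G/N)$. Consequently $R\cap\cg=\Fun(G/N)$, and the natural $G$-equivariant braided functor from the category of $\Fun(G/N)$-modules in $\cg$ to $\cb$ is fully faithful. By comparing dimensions we see that it is an equivalence.

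Finally, $X\mapsto X\ot A$ is a braided embedding of $\cg$ in $\cd_A^0$, because $\cg$ centralizes $A$ and $A\cap\cg=\1$. Its image contains $\Rep(G/N)$ and centralizes it. By (\ref{dim}), the image is the whole centralizer. So $\cd_A^0$ is a $G/N$-gauging of $\cb$, and $G/N$ has the same image in $O(D(L))$ as $G$. \qed

\begin{theorem}\label{lattice}
For a modular category $\cd$ with core $(\cb,\Gamma)$, the following are equivalent:\\
{\rm (i)} $\cd\simeq\cc_V$ for some $V$ of lattice type;\\
{\rm (ii)} $\cd\simeq\cc_V$ for some positive $V$ of lattice type;\\
{\rm (iii)} $\cb\simeq\cc(D(L))$ for a lattice $L$ such that $\Gamma$ lies in the image of $O(L)$.
\end{theorem}
\pf Theorem \ref{core}(i), with $U=V_L$ and $K=O(\hat L)$, shows that (iii) implies (ii). Clearly (ii) implies (i).

Assume (i). The module category of $V_L^K$ is a lattice gauging by Theorem \ref{orb}. By Theorem \ref{ext} and Proposition \ref{condense}, $\cd$ is a lattice gauging too, say a $G$-gauging of $\cc(D(L'))$. Choose a maximal Tannakian subcategory $\Rep(\tilde G)$ containing $\Rep(G)$. Its image in $\cc(D(L'))$ is given by a $G$-stable isotropic subgroup $I$. The core is then $\cc(I^\perp/I)=\cc(D(L'_I))$, and $\tilde G$ acts on $I^\perp/I$ through its quotient $G$. So (iii) holds for $L'_I$, by Theorem \ref{natale}(i). \qed

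\subsection{Categories of odd dimension}
Let $\Gamma$ be a group of odd order acting by isometries on a metric group $P$ of odd order. Call $P$ {\em anisotropic} if it has no nonzero $\Gamma$-stable isotropic subgroup. Let $\mathbf W(\Gamma)$ be the $\F_2$-vector space whose basis is the set of self dual simple $\Gamma$-modules of odd order. Let $w(P)\in\mathbf W(\Gamma)$ record the multiplicities, modulo $2$, of these modules as composition factors of $P$. For $I$ stable and isotropic, $P/I^\perp$ is dual to $I$, so $w(I^\perp/I)=w(P)$.

\begin{lemma}\label{aniso}
If $P$ is anisotropic, it is the orthogonal sum of $P^\Gamma$ and of pairwise nonisomorphic nontrivial simple modules. Each such module $S$ has a unique invariant form up to equivariant isometry. If $\Gamma$ is cyclic, the Gauss sum $|S|^{-1/2}\sum_{x\in S}q(x)$ equals $-1$.
\end{lemma}
\pf A simple submodule of $P$ is not isotropic, so it is nondegenerate and splits off. Let $S$ be a nontrivial summand and $F=\End_\Gamma(S)$, a finite field. The adjoint involution of $F$ is nontrivial. Otherwise $S$ would be absolutely irreducible and self dual over $F$, whereas a group of odd order has no nontrivial real irreducible Brauer character. The invariant symmetric forms on $S$ differ by elements of the fixed field $F^+$. The norm $F\to F^+$ is onto, so the nonzero ones are all isometric. In particular $S\perp S\cong S\perp(-S)$ is not anisotropic.

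If $\Gamma$ is cyclic, then $S\cong F$ and $q(x)=\chi(x\bar x)$ for a nontrivial additive character $\chi$ of $F^+$. So $\sum_xq(x)=1-(|F^+|+1)=-|S|^{1/2}$. \qed

\medskip
Let $d$ be an odd positive integer. Write $d=\ell^ad'$ with $\ell$ a prime, $a\geq1$ and $\ell\nmid d'$. We call $\ell$ {\em removable} if some power of $\ell$ is congruent to $-1$ modulo $d'$. This always holds when $d'=1$. To remove $\ell$ is to replace $d$ by $d'$. A removable prime stays removable when another one is removed, so repeated removal ends at a well defined divisor $r(d)$ of $d$. For example, $r(d)=1$ for prime powers, while $r(39)=39$ and $r(55)=55$. We have
\begin{equation}\label{eight}
r(d)>1\quad\Longrightarrow\quad 8\mid\varphi(d).
\end{equation}
Indeed, $r(d)$ then has at least two prime divisors. If $8\nmid\varphi(r(d))$, it has exactly two, both congruent to $3$ modulo $4$. By quadratic reciprocity one of them is a nonresidue modulo the other, and is therefore removable, a contradiction.

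Let $g$ be an isometry of $P$ of odd order. If $g$ has order $d$ on a simple $\F_p[g]$-module $S$, we call $d$ the {\em level} of $S$. Then $p\nmid d$, and $S$ is self dual if and only if some power of $p$ is $-1$ modulo $d$. For $r>1$ define $\nu_r(P,g)\in\Z/2$ to be the number of self dual composition factors of the $\langle g\rangle$-module $P$ whose level $d$ satisfies $r(d)=r$.

\begin{proposition}\label{necessary}
Let $L$ be a lattice with $D(L)$ of odd order, and let $g\in O(D(L))$ be an element of odd order in the image of $O(L)$. Then $\nu_r(D(L),g)=0$ for all $r>1$.
\end{proposition}
\pf Replacing a lift of $g$ by a suitable power, we get a lift $x\in O(L)$ of odd order. Let $X\subset L\ot\Q$ be the sum of the kernels of the cyclotomic polynomials $\Phi_d(x)$ with $r(d)=r$. Put $M=L\cap X$ and $M'=L\cap X^\perp$. The group $T=L/(M\oplus M')$ has odd order because $x$ does, and it embeds in both $D(M)$ and $D(M')$. The composition factors of $D(M)\oplus D(M')$ are those of $D(L)$, of $T$ and of the dual of $T$.

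A composition factor of $D(M)$ of characteristic $p$ is a quotient of $\Z[\zeta_d]$ for some $d$ with $r(d)=r$. Its level is the part $d'$ of $d$ prime to $p$. If the factor is self dual, then either $p\nmid d$ or $p$ is removable, so $r(d')=r$. In the same way, every self dual factor of $D(M')$ has level $d'$ with $r(d')\neq r$. Hence $T$ has no self dual factor. So the self dual factors of $D(M)$ are exactly those counted by $\nu_r(D(L),g)$, and all of them are nontrivial.

The Gauss sum of a metric group does not change on passing to $I^\perp/I$. By Lemma \ref{aniso}, the Gauss sum of $D(M)$ is $(-1)^{\nu_r(D(L),g)}$. By Milgram's formula \cite[Appendix 4]{MH} it also equals $e^{2\pi i\operatorname{rank}(M)/8}$, which is $1$ by (\ref{eight}). \qed

\begin{proposition}\label{sufficient}
Let $\Gamma\subset O(P)$, where $\Gamma$ and $P$ have odd order and $P$ is anisotropic. Suppose that $\nu_r(P,g)=0$ for all $g\in\Gamma$ and all $r>1$. Then there is a lattice $L$ with an action of $\Gamma$ such that $D(L)\cong P$ equivariantly.
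\end{proposition}
\pf For a group $H$ of odd order, let $\mathbf R(H)\subset\mathbf W(H)$ be the set of all $w(D(L))$, where $H$ acts on the lattice $L$ and $D(L)$ has odd order. This is a subspace. It contains the trivial modules $\F_p$, as the root lattices $A_{p-1}$ show.

{\em Step 1: if $C=\langle g\rangle\subset\Gamma$, then $w(\Res_CP)\in\mathbf R(C)$.} Let $d>1$ divide $|C|$. Let $E=\Q(\zeta_d)$, with different $\fd$ over $\Q$ and maximal real subfield $F$. For a totally positive $\delta\in\co_F$ prime to $2$, let $L_\delta$ be $\Z[\zeta_d]$ with the form $\Tr_{E/\Q}(\delta x\bar y)$ and with $g$ acting as $\zeta_d$. This is an even positive definite lattice, and $D(L_\delta)\cong\Z[\zeta_d]/\delta\fd$ as a module. The simple module $S_\fP=\Z[\zeta_d]/\fP$ is self dual exactly when $\fP=\bar\fP$. Therefore
\begin{equation}\label{delta}
w(D(L_\delta\oplus L_1))=\sum_{\fP=\bar\fP}v_\fP(\delta)\,[S_\fP]\ \in\ \mathbf R(C).
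\end{equation}
Every self dual simple module of level $d$ and odd order is $S_\fp$ for an odd prime $\fp$ of $F$ that is inert in $E$.

Suppose that $d$ is a prime power. Then $E/F$ is ramified at a finite prime, so $E$ is linearly disjoint from the narrow class field of $F$. By Chebotarev's theorem, the narrow class of $\fp^{-1}$ contains an odd prime $\fr$ that splits in $E$. Taking for $\delta$ a totally positive generator of $\fp\fr$ gives $[S_\fp]\in\mathbf R(C)$.

Suppose that $d$ is not a prime power. Then $E/F$ is unramified at all finite primes, so $E$ lies in the narrow class field. If $\fp$ and $\fq$ are odd inert primes, then every prime $\fr$ in the narrow class of $(\fp\fq)^{-1}$ splits in $E$. Taking $\fr$ odd and $(\delta)=\fp\fq\fr$ gives
\begin{equation}\label{pair}
[S_\fp]+[S_\fq]\in\mathbf R(C).
\end{equation}
Here $\fq$ may divide $d$. In particular, if $\ell$ is removable from $d=\ell^ad'$, then the primes $\fq$ above $\ell$ are inert and $S_\fq$ has level $d'$.

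By induction on $d$, a self dual simple module of level $d$ therefore lies in $\mathbf R(C)$ if $r(d)=1$. Otherwise it is congruent modulo $\mathbf R(C)$ to one of level $r(d)$, and any two of that level are congruent by (\ref{pair}). Since all $\nu_r(P,g)$ vanish, Step 1 follows.

{\em Step 2: $w(P)\in\mathbf R(\Gamma)$.} Artin's induction theorem gives integers $a_C$, indexed by cyclic subgroups, with $|\Gamma|\cdot1=\sum_Ca_C\Ind_C^\Gamma1$ as characters. Hence $|\Gamma|[P]=\sum_Ca_C[\Ind_C^\Gamma\Res_CP]$ in the Grothendieck group of finite $\Gamma$-modules. As $|\Gamma|$ is odd,
$$w(P)=\sum_Ca_C\,w(\Ind_C^\Gamma\Res_CP).$$
The composition factors of a metric $C$-group that are not self dual occur in dual pairs, so $w$ of its induced module depends only on $w$ of the group. By Step 1 we may replace $\Res_CP$ by $D(L_C)$ for a lattice $L_C$ with $C$-action. Since $\Ind_C^\Gamma D(L_C)=D(\Ind_C^\Gamma L_C)$, Step 2 follows.

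{\em Step 3.} Choose $L$ with $w(D(L))=w(P)$. After passing to a $\Gamma$-stable overlattice we may assume that $D(L)$ is anisotropic. By Lemma \ref{aniso}, $P=P_0\perp P_1$ and $D(L)\cong P_0'\perp P_1$, where $\Gamma$ acts trivially on $P_0$ and $P_0'$. Add to $L$ a lattice with trivial action and discriminant form $(-P_0')\perp P_0$. The overlattice given by the diagonal of $P_0'\perp(-P_0')$ has discriminant form $P$. \qed

\begin{theorem}\label{odd}
Let $\cd$ be a weakly group-theoretical modular category of odd dimension. Its core is $(\cc(P),\Gamma)$ for a metric group $P$. The category $\cd$ is realized by a vertex operator algebra of lattice type if and only if
$$\nu_r(P,g)=0\qquad\text{for all }g\in\Gamma\text{ and all }r>1.$$
\end{theorem}
\pf Let $\Rep(G)$ be a maximal Tannakian subcategory. By Theorem \ref{natale}(ii) and the dimension formula for gaugings, the core is pointed, and $G$ and $P$ have odd order. A nonzero $G$-stable isotropic subgroup of $P$ would give a symmetric subcategory of $\cd$ of odd dimension, hence a Tannakian one, that properly contains $\Rep(G)$. So $P$ is anisotropic. The theorem now follows from Theorem \ref{lattice} and Propositions \ref{necessary} and \ref{sufficient}. \qed

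\begin{corollary}
Let $\cd$ be a modular category whose Frobenius-Perron dimension is an odd integer. If this integer has at most two prime divisors, or is less than $33075$, then $\cd$ is realized by a positive vertex operator algebra of lattice type.
\end{corollary}
\pf The category $\cd$ is weakly group-theoretical, by \cite{ENO2} in the first case and by \cite{N1} in the second. If some $\nu_r(P,g)$ is nonzero, then $P$ has a self dual factor of order $p^{2k}$ and level $d$, where $d$ has at least two prime divisors and $p^k\equiv-1\pmod d$. Then $d^2p^{2k}$ divides $\FPdim\cd$. This number has at least three prime divisors and is at least $15^2\cdot14^2>33075$. \qed

\subsection{Two categories that do not come from lattices}
Let $\Gamma\subset O(P)$. By \cite{ENO3}, a $\Gamma$-gauging of $\cc(P)$ inducing this action exists as soon as $H^3(\Gamma,P)=0$ and $H^4(\Gamma,\C^\times)=0$. These groups vanish if $|\Gamma|$ is prime to $|P|$ and the Sylow subgroups of $\Gamma$ are cyclic. The gauging is weakly group-theoretical, and hence unitary \cite{GHR}. If $P$ is a simple $\Gamma$-module, its core is $(\cc(P),\Gamma)$. We apply this in two cases.

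(a) Let $P=\F_{109^2}$ with $q(x)=\exp(2\pi i\,x\bar x/109)$. Let $\Gamma$ be the subgroup of order $55$ in the group of elements of norm one, which has order $110$. The resulting category $\cd_a$ has dimension $5995^2$.

(b) Let $\zeta=\zeta_{163}$ and $F=\Q(\zeta+\zeta^{-1})$. The cubic subfield of $F$ has class number $4$ \cite{S}, and $F$ is totally ramified over it at $163$. So the class number of $F$ is even. Choose a prime $\fp$ of $F$ of degree one, above a prime $p\nmid326$, whose ideal class is not a square. Let $P=\Z[\zeta]/\fp\Z[\zeta]$ with $q(x)=\exp(2\pi i\,x\bar x/p)$. Let $\Gamma$ be the dihedral group of order $326$ generated by multiplication $t$ by $\zeta$ and complex conjugation $s$. Call the resulting category $\cd_b$.

\begin{theorem}\label{examples}
The unitary weakly group-theoretical modular categories $\cd_a$ and $\cd_b$ are not the module categories of any extension of a finite orbifold of a lattice vertex operator algebra.
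\end{theorem}
\pf In case (a), $P$ is a self dual simple module of level $55$ for a generator $g$ of $\Gamma$. So $\nu_{55}(P,g)=1$, and Theorem \ref{odd} applies.

In case (b), suppose that there is such an extension. By Theorem \ref{lattice} there are a lattice $L$ with $D(L)\cong P$ and a finite group $\tilde\Gamma\subset O(L)$ mapping onto $\Gamma$. Take $\tilde\Gamma$ minimal. The kernel of $\tilde\Gamma\to\Gamma$ then lies in the Frattini subgroup, so only the primes $2$ and $163$ divide $|\tilde\Gamma|$. The central idempotent $e$ of the irreducible rational representation $\Q(\zeta)$ therefore lies in $\Z[\frac1{326}][\tilde\Gamma]$, and it acts on $P$ as the identity.

Let $M$ be the sublattice of $L$ on which $e=1$ and $s=1$. This makes sense because $\tilde\Gamma$ acts on $e(L\ot\Q)$ through $\Gamma$. The ring $\co_F=\Z[t+t^{-1}]$ acts on $M$ by self adjoint operators. After inverting $326$, the lattice $M$ is an orthogonal summand of $L$, and
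$$D(M)[\tfrac1{326}]\cong P^s\cong\co_F/\fp.$$
So the order ideal of the $\co_F$-module $D(M)$ is $\fp$ times a product of primes above $2$ and $163$. These primes are principal: $2$ is a primitive root modulo $163$ and so is inert in $F$, and the prime above $163$ is generated by $2-\zeta-\zeta^{-1}$.

On the other hand, $\co_F$ is monogenic, so its different is principal and $M^*\cong\Hom_{\co_F}(M,\co_F)$. Hence the class of the order ideal of $M^*/M$ is the square of the Steinitz class of $M$. This contradicts the choice of $\fp$. \qed

\begin{remark}
The two obstructions are of different kinds. The first uses that $L$ is positive definite, through Milgram's formula. The proof of the second applies to any finite group of isometries of an even lattice of any signature. By Theorem \ref{core}(ii), realizing $\cd_a$ is equivalent to finding a positive $U$ with module category $\cc(\F_{109^2})$ and an automorphism of finite order that acts on the irreducible modules as a generator of $\Gamma$. By Proposition \ref{necessary}, such a $U$ is not a lattice vertex operator algebra.
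\end{remark}

\end{document}
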